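# Lifetimes of surface plasmons

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cavity of permittivity $-n<-1$ carries surface plasmons, whose resonances are known to approach the real axis faster than any power of the frequency. We find their lifetimes on the exponential scale. For a strictly convex analytic cavity in $\mathbb R^d$ the widths are exponentially small. When $n$ exceeds a threshold depending on the shape, we compute the exact exponent of the largest width from the complexified geodesics of the boundary. In the plane, all plasmons have this exponent. For every $n>1$ we also prove a sharp isoperimetric inequality: among smooth non-trapping cavities of given mean width, the ball, and only the ball, maximizes the exponent. Both results extend to the full Maxwell system, the second among star-shaped cavities.

## 1. Introduction

A body with negative permittivity guides light along its surface. On a flat interface these waves, the surface plasmons, do not radiate. On a curved interface they leak by tunnelling, at a rate given by the imaginary part of a scattering resonance. Fang and Galkowski [FG] counted these resonances in a scalar model and showed that the leakage is smaller than any power of the frequency. In this article we ask how long a plasmon actually lives, and which shape keeps it longest.

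We state the results first for the scalar model, and turn to Maxwell's equations in Section 1.1. Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded non-trapping domain with smooth connected boundary $\Gamma$ and outward normal $\nu$. Fix a constant $n>1$, and put $\varepsilon=-n$ in $\Omega$ and $\varepsilon=1$ outside. A number $\lambda$ with $\operatorname{Re}\lambda>0$ is a *resonance* if
$$-\operatorname{div}(\varepsilon^{-1}\nabla u)=\lambda^2u\tag{S}$$
has a non-zero outgoing solution $u\in H^1_{\rm loc}(\mathbb R^d)$. Outgoing means that, near infinity, $u$ is the image of a compactly supported function under the free outgoing resolvent.

Let $\mathcal P$ be the set of resonances with $\operatorname{Im}\lambda\ge-c_0$ and $\operatorname{Re}\lambda$ sufficiently large, where $c_0>0$ is small. By [FG], these satisfy $\operatorname{Im}\lambda=O(|\lambda|^{-\infty})$, and the boundary values of their resonant states concentrate on
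$$\Sigma=\{(x,\xi)\in T^*\Gamma:|\xi|=\beta\},\qquad \beta=\cosh a:=\sqrt{\frac n{n-1}},\quad a>0.$$
We measure lifetimes by
$$S(\lambda)=-\frac{\log|\operatorname{Im}\lambda|}{2\operatorname{Re}\lambda},\qquad W(k)=\sup\{|\operatorname{Im}\lambda|:\lambda\in\mathcal P,\ \operatorname{Re}\lambda\ge k\},$$
with $\sup\emptyset=0$. Limits in $\lambda$ are taken as $\lambda\to\infty$ in $\mathcal P$.

Suppose that $\Gamma$ is analytic and *strictly convex*, meaning that all principal curvatures are positive. Denote their extreme values by $\kappa_{\min}$ and $\kappa_{\max}$. For $\rho=(x,\xi)\in\Sigma$, let $\gamma_\rho:\mathbb R\to\Gamma\subset\mathbb R^d$ be the unit speed geodesic leaving $x$ in the direction $\xi$. These curves extend holomorphically to a common strip, and we set
$$M(\tau)=\max_{\rho\in\Sigma}|\operatorname{Im}\gamma_\rho(i\tau)|,\qquad S_*=\max_{0\le\tau\le\tau_1}\big(\beta\tau-M(\tau)\big).\tag{1.1}$$
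Here $\tau_1>0$ is a small number, chosen below, which depends only on $\Gamma$. We call $\rho$ *extremal* if $|\operatorname{Im}\gamma_\rho(i\tau_*)|=M(\tau_*)$ for a maximizer $\tau_*$ in the definition of $S_*$.

**Theorem 1.1.** *Let $\Gamma$ be analytic and strictly convex. For every $n>1$,*
$$\liminf S(\lambda)\ge S_*>0.$$
*There is $n_0=n_0(\Gamma)$ such that the following hold for every $n\ge n_0$.*

1. *$W(k)=e^{-2(S_*+o(1))k}$ as $k\to\infty$.*
2. *Let $\lambda_j\in\mathcal P$ tend to infinity. If the normalized boundary values of corresponding resonant states have an extremal point in their semiclassical wavefront set, then $\liminf S(\lambda_j)=S_*$.*
3. *If $d=2$, then $S(\lambda)\to S_*$ along all of $\mathcal P$.*

**Remark 1.2.** For large $n$ the maximum in (1.1) is attained near $0$, so the choice of $\tau_1$ is immaterial. Expanding gives
$$S_*=\frac{1}{3\kappa_{\max}\,n^{3/2}}+O(n^{-5/2}).\tag{1.2}$$
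To leading order, then, the loss is set by the tightest bend of the surface.

The second theorem needs no analyticity, convexity or large contrast. Let $2r_\Omega$ be the mean width of $\Omega$, so that $r_\Omega$ is the average of $\max_{x\in\Gamma}x\cdot e$ over unit vectors $e$. In the plane, $2\pi r_\Omega$ is the perimeter of the convex hull. Put
$$S_0=a\cosh a-\sinh a.$$

**Theorem 1.3.** *Let $n>1$. There is a number $S_\Omega\le S_0r_\Omega$, with strict inequality unless $\Omega$ is a ball, such that*
$$W(k)\ge e^{-2(S_\Omega+o(1))k}.$$
*If $d=2$, then $\limsup S(\lambda)\le S_\Omega$. In any dimension, if $\Gamma$ is strictly convex, then $\limsup S(\lambda)\le S_0/\kappa_{\min}$. For a ball, $S(\lambda)\to S_0r_\Omega$.*

Thus, in a non-circular planar cavity, every high frequency plasmon has a smaller exponent than those of the disk with the same perimeter.

**Relation with previous work:**

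Plasmon resonances of planar cavities were constructed by Carvalho and Moitier [CM]. Interface modes in higher dimensions were studied by Colin de Verdière [CdV]. Our starting point is [FG], whose description of the Dirichlet-to-Neumann maps we use. For general shapes, [CM] and [FG] bound the widths by $O(|\lambda|^{-\infty})$.

For the analogous Rayleigh waves in elasticity, Vodev [Vo] found exponentially narrow resonances when the boundary is analytic. Exponential lower bounds with unspecified constants go back to Burq [Bu]; see [Bel] for elasticity. Exact exponents are known for shape resonances [HS, DM] and Helmholtz resonators [DGM], where the barrier is a region of physical space. Here the barrier lies in phase space. A related tunnelling problem is the decay of Steklov eigenfunctions, which Galkowski and Toth [GT] determined to first order at the boundary.

In the physics literature, the attenuation of a surface wave by a gentle bend was computed by Berry [Ber], and (1.2) is a rigorous law of this type. Complex rays are used formally in [CLOT], and for dielectric cavities in [WC]. We know of no earlier proof of an exact exponent for surface waves on a body without symmetry, nor of an isoperimetric inequality for such an exponent.

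**Comments on the hypotheses:**

1. The permittivity is constant and real, so radiation is the only loss.
2. For $1<n<n_0$ and $\Gamma$ as in Theorem 1.1, we obtain exponential bounds on both sides for every plasmon. We do not claim that $S_*$ is sharp in this range.
3. For $d\ge3$ a plasmon may avoid the extremal directions, and we do not claim that all plasmons share one exponent.

### 1.1. Maxwell's equations

In $\mathbb R^3$, with permeability $1$, the magnetic field solves
$$\operatorname{curl}(\varepsilon^{-1}\operatorname{curl}u)=\lambda^2u.\tag{M}$$
Resonances are defined by non-zero solutions $u\in H^1_{\rm loc}(\mathbb R^3;\mathbb C^3)$ with outgoing components. The quantities $\mathcal P$, $S(\lambda)$ and $W$ are then defined as before.

**Theorem 1.4.** *Theorem 1.1 holds for* (M). *Theorem 1.3 holds for* (M) *provided that $\Omega$ is strictly star-shaped, that is, $x\cdot\nu>0$ on $\Gamma$ for some choice of origin.*

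We treat (S) and (M) together, so Theorem 1.4 needs no separate proof. In case (M), $\Omega$ is always assumed strictly star-shaped, and hence non-trapping.

### 1.2. Outline and ideas from the proof

The width of a resonance with real part $k$ is, up to powers of $k$, the squared norm of a far field $F$. This function extends holomorphically from the unit sphere to the complex quadric $\mathcal Q=\{\omega\in\mathbb C^d:\omega\cdot\omega=1\}$. The regularized upper limit $v$ of $k^{-1}\log|F|$ is plurisubharmonic, and it is bounded by
$$H(\omega)=\max_{x\in\Gamma}x\cdot\operatorname{Im}\omega .$$
Away from the real sphere, $F$ is an FBI transform of the boundary value. Hence $v$ *touches* $H$ at points corresponding to the wavefront set. This contact prevents $v$ from being too negative on the real sphere. On complexified great circles the resulting inequality is explicit, and it gives Theorem 1.3.

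For analytic $\Gamma$ we prove a better upper bound on $v$. The key point is that layer potentials on a strictly convex surface are exponentially close to diagonal with respect to $\sqrt{-\Delta_\Gamma}$, at a rate which does not degenerate at glancing. Hopf's lemma then carries the contact with this better bound along a complexified geodesic, in the manner of Kashiwara's watermelon theorem (see [Sj]). For an extremal geodesic the contact reaches the real sphere, where $v$ must equal $-S_*$.

### 1.3. Structure of the paper

Section 2 recalls the results we use from [FG]. Section 3 reduces both models to an equation on $\Gamma$ and converts narrow resonances into quasimodes. Theorem 1.3 is proved in Section 4. Section 5 contains the exponential estimates, and Section 6 proves Theorem 1.1.

## 2. Preliminaries

### 2.1. Semiclassical notation

We write $k=\operatorname{Re}\lambda$, $h=1/k$ and $N=\sqrt{-\Delta_\Gamma}$. Scalar operators act on each Cartesian component of a vector field. The norms of $L^2(\Gamma)$ and $H^s_h(\Gamma)$ are $\|\cdot\|$ and $\|\cdot\|_s$. The dot product is complex bilinear. Constants may depend on $\Gamma$ and $n$ unless we say otherwise.

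We use the semiclassical calculus of [DZ, Appendix E]. In particular, $\rho\notin\operatorname{WF}_h(f_j)$ means that $\|Af_j\|=O(h_j^\infty)$ for some $A$ elliptic at $\rho$. A *shell cutoff* is an operator $X=\chi(hN)$, where $\chi\in C_c^\infty((1,\infty);[0,1])$ equals $1$ near $\beta$. For $r=|\xi|$ we put
$$q_+=\sqrt{r^2-1},\qquad q_-=\sqrt{r^2+n},\qquad p=q_+-q_-/n .$$

### 2.2. Dirichlet-to-Neumann maps

Given $f$ on $\Gamma$, let $u_+$ be the outgoing solution of $(\Delta+\lambda^2)u_+=0$ outside $\Omega$, and let $u_-$ solve $(\Delta-n\lambda^2)u_-=0$ in $\Omega$, both with boundary value $f$. Set $\Lambda_\pm(\lambda)f=\mp\partial_\nu u_\pm$. For fixed $\lambda$, these are classical pseudodifferential operators with principal symbol $|\xi|$, equal to their transposes.

For $|\operatorname{Im}\lambda|\le1$ and $k$ large, the following hold [FG, §§3.1–3.2, 4.4–4.5].

**(D1)** The maps $\Lambda_\pm$ are holomorphic in $\lambda$, and $h\Lambda_\pm=O(1):H^1_h\to L^2$.

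**(D2)** We have $h\Lambda_-\in\Psi^1_h$, with symbol $q_-$. If $X\in\Psi^0_h$ and $\operatorname{WF}_h(X)\subset\{|\xi|>1\}$, then $hX\Lambda_+$ and $h\Lambda_+X$ lie in $\Psi^1_h$, with symbol $\sigma(X)q_+$.

**(D3)** If $X$ is a shell cutoff, then $X\partial_\lambda(\Lambda_+-n^{-1}\Lambda_-)\in\Psi_h^{\rm comp}$, with symbol $-\sigma(X)(q_+^{-1}+q_-^{-1})$. The outgoing solution with boundary value $Xf$ is $O(h^\infty)\|f\|$ in $H^2$ on compact subsets of $\mathbb R^d\setminus\overline\Omega$.

We also use the standard elliptic parametrix at non-real frequencies. If $\lambda=z/h$, with $z$ in a compact subset of the open first quadrant, then $h\Lambda_\pm\in\Psi_h^1$, with symbols $\sqrt{r^2-z^2}$ and $\sqrt{r^2+nz^2}$.

## 3. Reformulation as a problem on the interface

### 3.1. The boundary operator

Define
$$T(\lambda)=\Lambda_+(\lambda)-n^{-1}\Lambda_-(\lambda)-B,$$
where $B=0$ in case (S), and in case (M)
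$$(Bf)_i=(1+n^{-1})\sum_j(\nu_i\partial_j-\nu_j\partial_i)f_j .$$
This is a formally self-adjoint tangential differential operator. The symbol $b$ of $hB$ is Hermitian, with eigenvalues $0$ and $\pm(1+n^{-1})|\xi|$.

Let $u$ equal $u_\pm$ on the two sides of $\Gamma$. In case (S), the equation $Tf=0$ is equivalent to (S). In case (M), we integrate by parts as in Costabel [Co] and obtain, for test fields $\varphi$,
$$\int\varepsilon^{-1}(\operatorname{curl}u\cdot\operatorname{curl}\bar\varphi+\operatorname{div}u\operatorname{div}\bar\varphi)-\lambda^2u\cdot\bar\varphi\,dx=\langle Tf,\varphi|_\Gamma\rangle.\tag{3.1}$$

On $\{|\xi|>1\}$ the symbol of $hT$ is $p-b$. The function $p$ vanishes only at $\beta$, with $p'(\beta)>0$, and $p\sim(1-n^{-1})r$ at infinity. In case (M) the other two eigenvalues are
$$q_++r-(q_-+r)^{-1}\ge r/2,\qquad q_+-r-(q_-+r)/n\le-r/n .$$
Hence $hT$ is elliptic on $\{|\xi|>1\}\setminus\Sigma$, including fibre infinity. For fixed $\lambda$, the operator $T:H^1\to L^2$ is elliptic with Hermitian principal symbol, so it is Fredholm of index zero.

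### 3.2. A priori estimates

**Lemma 3.1.** *There are $c_0,\delta_0>0$ such that the following hold for $|\operatorname{Im}\lambda|\le c_0$ and $k$ large. First,*
$$\|f\|\le C\|hTf\|\qquad\text{if }f=1_{[0,1+\delta_0]}(hN)f.\tag{3.2}$$
*Next, let $X=\chi(hN)$ be a shell cutoff. Let $X'$ be either $0$ or a shell cutoff $\chi_1(hN)$ with $\chi=1$ near $\operatorname{supp}\chi_1$. Then*
$$\|(1-X)f\|_1\le C\|(1-X')hTf\|+O(h^\infty)\|f\|,\tag{3.3}$$
$$\|f\|_1\le C\|(hT-iX)f\|.\tag{3.4}$$
*Finally, $\lambda$ is a resonance if and only if $\ker T(\lambda)\neq0$, and the kernel consists of the boundary values of the resonant states.*

*Proof.* In case (S), [FG, Lemma 6.1] states that $\|f\|_{3/2}\le C\|(hT-iX)f\|_{1/2}$. Together with (D2), this gives (3.2).

In case (M), suppose first that $\lambda=k$ is real. The Morawetz–Ludwig identity [ML], integrated over the exterior and summed over components, gives
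$$\int_\Gamma(x\cdot\nu)\big(|h\Lambda_+f|^2+|f|^2-|h\nabla_\Gamma f|^2\big)\le2\operatorname{Re}\langle h\Lambda_+f,Lf\rangle,$$
where $L=hx\cdot\nabla_\Gamma-i|x|+h(d-1)/2$. Write $h\Lambda_+=hT+A$. The symbol $\sigma(A)=q_-/n+b$ is Hermitian, and it is invertible on $|\xi|=1$. Hence $\sigma(A)^2+1-|\xi|^2\ge c$ on $|\xi|\le1+2\delta_0$, for small $\delta_0$. The symbol of $L^*A$ is skew-Hermitian. Gårding's inequality therefore gives
$$c\|f\|^2\le Ch\|f\|^2+C\|f\|\,\|hTf\|,$$
which is (3.2). By (D1) and Cauchy's estimate,
$$\|T(\lambda)-T(k)\|_{H^1_h\to L^2}\le Ck|\operatorname{Im}\lambda|,\tag{3.5}$$
so (3.2) persists in a small strip.

The elliptic parametrix gives (3.3) and (3.4) microlocally in $|\xi|>1$. For the remaining part, apply (3.2) to $\chi_0(hN)f$, where $\chi_0=1$ near $[0,1]$ and $\chi_0$ is supported close to $[0,1]$. By (D2), the commutator $[hT,\chi_0(hN)]$ is microlocalized in the elliptic set, where $f$ has already been estimated.

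It remains to prove the last statement in case (M). Solutions of (M) are divergence free, so $Tf=0$ by (3.1). Conversely, let $Tf=0$. Taking gradients as test fields in (3.1) shows that $g=\varepsilon^{-1}\operatorname{div}u$ is an outgoing solution of $-\Delta g=\lambda^2\varepsilon g$ on $\mathbb R^3$. Thus $g\in H^2_{\rm loc}$ and $(\Lambda_++\Lambda_-)(g|_\Gamma)=0$. The argument above applies to $\Lambda_++\Lambda_-$, with $\sigma(A)=-q_-$ and with no characteristic set. It shows that this operator is injective, after decreasing $c_0$. So $g=0$ and $u$ solves (M). ∎

Let $X$ be a shell cutoff. By (D3) and Green's formula in a large ball,
$$X\big(T(\lambda)^*-T(\bar\lambda)\big)X=O(h^\infty).\tag{3.6}$$
By (D3) and Gårding's inequality,
$$\operatorname{Re}\langle\partial_\lambda T\,Xf,Xf\rangle\le-c\|Xf\|^2+O(h^\infty)\|f\|^2.\tag{3.7}$$

**Lemma 3.2.** *The operator $T(\lambda)$ is invertible in the open first quadrant. For $k$ large,*
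$$\operatorname{Im}\langle T^{-1}\psi,\psi\rangle\ge c\operatorname{Im}\lambda\,\|T^{-1}\psi\|_{-1/2}^2,\qquad0<\operatorname{Im}\lambda\le Ck.\tag{3.8}$$
*For each $J$ and $k$ large,*
$$\|T(\lambda)^{-1}\|_{L^2\to L^2}\le C/|\operatorname{Im}\lambda|,\qquad h^J\le|\operatorname{Im}\lambda|\le c_0.\tag{3.9}$$
*In particular, $\operatorname{Im}\lambda=O(h^\infty)$ on $\mathcal P$ in both cases.*

*Proof.* In the first quadrant, Green's formula gives
$$-\operatorname{Im}\langle Tf,f\rangle=\operatorname{Im}(\lambda^2)\|u\|^2_{L^2(\mathbb R^d)}.$$
This proves injectivity, and hence invertibility. Given $g$, choose $\varphi$ with $\varphi|_\Gamma=0$, $h\partial_\nu\varphi=g$ and $\|\varphi\|_{H_h^2(\Omega)}\le Ch^{1/2}\|g\|_{1/2}$. Testing the equation for $u_-$ against $\varphi$ gives $\|f\|_{-1/2}^2\le Ck\|u_-\|^2_{L^2(\Omega)}$. This proves (3.8).

By (3.6) at $\lambda=k$, and by (3.7),
$$c|\operatorname{Im}\lambda|\,\|Xf\|^2\le|\langle TXf,Xf\rangle|+O(h^\infty)\|f\|^2 .$$
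By (3.3), $\|TXf\|\le C\|Tf\|+O(h^\infty)\|f\|$. These two bounds and (3.3) give (3.9). ∎

### 3.3. From narrow resonances to quasimodes

For real $k$, define the *far field* of $f$ by
$$F(\omega)=\int_\Gamma\big(h\Lambda_+(k)f-i(\omega\cdot\nu)f\big)e^{-ik\omega\cdot x}\,dS(x),\qquad\omega\in\mathcal Q .$$
Green's representation formula and conservation of flux give, with a constant $c_d>0$,
$$-\operatorname{Im}\langle T(k)f,f\rangle=c_dk^d\|F\|^2_{L^2(\mathbb S^{d-1})}.\tag{3.10}$$

**Definition 3.3.** Let $S>0$. An *$S$-quasimode* is a sequence $(k_j,f_j)$ with $k_j\to\infty$ real, $\|f_j\|=1$ and $\|T(k_j)f_j\|\le e^{-2Sk_j}$.

By (3.3), a quasimode satisfies $f_j=Xf_j+O_{H^1_h}(h^\infty)$ for every shell cutoff $X$. Its wavefront set is therefore a non-empty subset of $\Sigma$.

If $d=2$, propagation of singularities for the real symbol $p(|\xi|)$ shows that the wavefront set contains one of the two circles making up $\Sigma$.

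**Lemma 3.4.** *Let $\lambda\in\mathcal P$, $T(\lambda)f=0$ and $\|f\|=1$. Then*
$$\|T(k)f\|\le Ck|\operatorname{Im}\lambda|,\qquad|\operatorname{Im}\lambda|\le Ck^d\|F\|^2_{L^2(\mathbb S^{d-1})}.$$
*In particular, if $\liminf S(\lambda_j)>S$, the boundary values form an $S$-quasimode for large $j$.*

*Proof.* By (3.3), $f=Xf+O_{H_h^1}(h^\infty)$. The first bound then follows from (3.5). For the second, use (3.7) and (3.10) in the identity
$$0=\operatorname{Im}\langle T(k)f,f\rangle+\int_0^{\operatorname{Im}\lambda}\operatorname{Re}\langle\partial_\lambda T(k+iy)f,f\rangle\,dy .\qquad∎$$

If all resonances are narrow, we can also prescribe a point of the wavefront set. The proof adapts the maximum principle arguments of Tang–Zworski [TZ] and Stefanov [St]. It does not require the resonances to be simple or separated.

**Proposition 3.5.** *Suppose that $W(k_j)\le e^{-2Sk_j}$ along a sequence $k_j\to\infty$. Then for every $\rho\in\Sigma$ and $0<S'<S$ there is an $S'$-quasimode whose wavefront set contains $\rho$.*

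*Proof.* Fix a small $\eta>0$, and put
$$k=k_j/(1-3\eta),\qquad y_0=e^{-2Sk_j},\qquad y=k^{-d},\qquad I=[(1-2\eta)k,(1+2\eta)k].$$
Let $\psi$ be a normalized coherent state at $\rho$ with parameter $h=1/k$. In case (M), we polarize it along $\ker b(\rho)$. Set
$$m(\lambda)=\langle T(\lambda)^{-1}\psi,\psi\rangle .$$

*Step 1: $\operatorname{Im}m$ has mass near $k$.* For fixed $z$ in the open first quadrant, the elliptic parametrix and (3.8) give
$$k\,m(kz+iy)\longrightarrow\Big(\sqrt{\beta^2-z^2}-n^{-1}\sqrt{\beta^2+nz^2}\Big)^{-1}.$$
These are Herglotz functions of $z^2$, so their boundary measures converge vaguely. The limit is real for real $z$ near $1$, and it has a simple pole at $1$. Choose a real $\theta\in C_c^\infty((1-\eta,1+\eta))$ with $\theta(1)=1$. Then
$$\int\theta(\mu/k)\operatorname{Im}m(\mu+iy)\,d\mu\to c_1>0,\qquad\int_I\operatorname{Im}m(\mu+iy)\,d\mu=O(1).\tag{3.11}$$
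By (3.8), $|m|^2\le Cy^{-1}\operatorname{Im}m$ on this line. Hence
$$\int_I|m(\mu+iy)|\,d\mu\le C(k/y)^{1/2}.\tag{3.12}$$

Take $X=\chi(N/k)$, with $\chi=1$ near $[(1-3\eta)\beta,(1+3\eta)\beta]$. By (3.3) and (3.9), $(1-X)T(\mu\pm iy)^{-1}\psi=O(h^\infty)$ for $\mu\in I$. So (3.6) gives
$$m(\mu-iy)=\overline{m(\mu+iy)}+O(h^\infty).\tag{3.13}$$

*Step 2: crude bounds.* By (3.4), the operator $K=ik(T-ikX)^{-1}X$ is holomorphic for $\operatorname{Re}\lambda$ near $I$ and $|\operatorname{Im}\lambda|<c_0$. Its trace norm is $O(k^{d-1})$, and $T=(T-ikX)(1+K)$. Thus $D=\det(1+K)$ satisfies
$$|D|\le e^{Ck^{d-1}},\qquad|Dm|\le e^{Ck^{d-1}};$$
see [DZ, Appendix B]. On the line $\operatorname{Im}\lambda=c_0/8$ we have $|D|\ge e^{-Ck^d}$, by (3.9) and the identity $(1+K)^{-1}=1-ikT^{-1}X$.

Apply Jensen's formula and Cartan's minimum modulus estimate [DZ, Appendix D] in discs centred on this line. They show that $m$ has $L=O(k^{d+1})$ poles $\lambda_1,\dots,\lambda_L$ in $I+i[-y,y]$, counted with order. Moreover, after moving the endpoints of $I$ by at most $1$, the vertical sides of this rectangle are at distance at least $k^{-d-1}$ from the poles, and $|m|\le\exp(k^{d+1})$ on them. By hypothesis, $-y_0\le\operatorname{Im}\lambda_l\le0$.

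*Step 3: the residues.* Consider the entire function
$$w(\lambda)=\frac1{\sqrt\pi\,y}\int\theta(\mu/k)e^{-(\lambda-\mu)^2/y^2}d\mu .$$
On the rectangle, $w=\theta(\operatorname{Re}\lambda/k)+O(y/k)$. On the vertical sides, $|wm|\le1$. Integrating around the rectangle and using (3.11)–(3.13), we find
$$\Big|\sum\operatorname{Res}(wm)\Big|\to c_1/\pi.\tag{3.14}$$

*Step 4: a peak of $m$.* Let
$$\mathfrak m=\max_{\mu\in I}|m(\mu+iy_0)|,\qquad\mathcal B(\lambda)=\prod_{l=1}^L\frac{\lambda-\lambda_l}{\lambda-\bar\lambda_l-2iy_0}.$$
The function $w\mathcal Bm$ is holomorphic on $I+i[-y,y_0]$, and $|\mathcal B|\le1$ there. The maximum principle and (3.9) give $|w\mathcal Bm|\le C(\mathfrak m+y^{-1})$.

The boundary of the set $\{\operatorname{Im}\lambda<y_0\}\cap\bigcup_l\{|\lambda-\lambda_l|<Ly_0\}$ encloses all the poles. It has length $O(L^2y_0)$, and $|\mathcal B|\ge(1+4/L)^{-L}\ge e^{-4}$ on it. Computing (3.14) on this contour gives $c\le L^2y_0(\mathfrak m+y^{-1})$. Since $y_0$ is exponentially small,
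$$\mathfrak m\ge ck^{-2d-2}/y_0 .$$

Let $\mu\in I$ attain $\mathfrak m$, and let $g=T(\mu+iy_0)^{-1}\psi$. Then $\|g\|\ge\mathfrak m$, while $\|g\|_1\le C/y_0$ by (3.8) and (3.3). By (3.5), $f=g/\|g\|$ satisfies
$$\|T(\mu)f\|\le Ck^{2d+3}y_0,\qquad|\langle f,\psi\rangle|\ge ck^{-2d-2}.$$
Finally, let $\eta\to0$ slowly with $j$, so that $\mu/k\to1$ and $k/k_j\to1$. The first bound gives an $S'$-quasimode. The second puts $\rho$ in its wavefront set. ∎

## 4. The far field in complex directions

### 4.1. Contact with the support function

Call $x_0\in\Gamma$ *strictly exposed* if $\nu(x_0)\cdot(x_0-x)\ge c|x-x_0|^2$ for all $x\in\Gamma$ and some $c>0$. This is an open condition. For almost every unit vector $e$, the maximum of $e\cdot x$ on $\Gamma$ is attained at such a point. This follows from Sard's theorem and the almost everywhere differentiability of the support function.

For $\rho=(x,\xi)\in T^*\Gamma$ with $|\xi|>1$, let
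$$\omega_\rho=\xi+i\sqrt{|\xi|^2-1}\,\nu(x)\in\mathcal Q .$$
Given an $S$-quasimode with far fields $F_j$, let $v$ be the upper semicontinuous regularization of $\limsup_jk_j^{-1}\log|F_j|$. We use the standard properties of such limits, including Hartogs' lemma; see [Hö, Chapter III].

**Lemma 4.1.** *The function $v$ is plurisubharmonic on $\mathcal Q$, possibly $\equiv-\infty$. It satisfies $v\le H$ on $\mathcal Q$ and $v\le-S$ on $\mathbb S^{d-1}$. If $\rho_0\in\operatorname{WF}_h(f_j)$ lies over a strictly exposed point, then $v(\omega_{\rho_0})=H(\omega_{\rho_0})$.*

*Proof.* Locally uniformly, $|F_j|\le Ce^{k_jH}$. This gives plurisubharmonicity and $v\le H$.

By (3.10), $\|F_j\|_{L^2(\mathbb S^{d-1})}\le Ce^{-Sk_j}$. Each derivative of $F_j$ is polynomially bounded on the sphere, so interpolation gives $|F_j|\le e^{-(S-o(1))k_j}$ there. Every point of $\mathcal Q$ lies on a complexified great circle. The three lines theorem on these circles gives
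$$k_j^{-1}\log|F_j(\omega)|\le-S+C|\operatorname{Im}\omega|+o(1)$$
near the sphere. Hence $v\le-S$ on the sphere.

Suppose that $v(\omega_{\rho_0})<H(\omega_{\rho_0})$. For $\rho=(x',\xi)$ near $\rho_0$ we have $H(\omega_\rho)=x'\cdot\operatorname{Im}\omega_\rho$. So Hartogs' lemma shows that $e^{ik_j\omega_\rho\cdot x'}F_j(\omega_\rho)$ is exponentially small, uniformly near $\rho_0$. This quantity equals
$$\mathcal F_1(h\Lambda_+f_j)+\mathcal F_{-i\omega_\rho\cdot\nu}f_j,\qquad\mathcal F_\alpha g(\rho):=\int_\Gamma e^{-ik\omega_\rho\cdot(x-x')}\alpha(\rho,x)g(x)\,dS(x).$$
The phase $-\omega_\rho\cdot(x-x')$ vanishes at $x=x'$ and has $x$-differential $-\xi$ there. Its imaginary part is at least $c|x-x'|^2$. It is therefore an FBI phase.

By complex stationary phase (see [WZ]), if $\theta$ is a cutoff near $\rho_0$, then $h^{-3(d-1)/2}\mathcal F_1^*\theta\mathcal F_\alpha$ is a pseudodifferential operator. Its symbol is a positive multiple of $\theta(\rho)\alpha(\rho,x')$. Now use $f_j=Xf_j+O(h^\infty)$, (D2), and the identity $-i\omega_\rho\cdot\nu(x')=q_+$. We obtain $Af_j=O(h^\infty)$, where $\sigma(A)(\rho_0)$ is a positive multiple of $2q_+$. Thus $\rho_0\notin\operatorname{WF}_h(f_j)$. ∎

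### 4.2. An inequality on great circles

Fix orthonormal vectors $e_1,e_2$, and let $e(\theta)=\cos\theta\,e_1+\sin\theta\,e_2$. For $t\ge0$,
$$e(\theta+it)=\cosh t\,e(\theta)+i\sinh t\,e'(\theta),\qquad H(e(\theta+it))=\sinh t\;\mathfrak h(\theta),$$
where $\mathfrak h(\theta)=\max_{x\in\Gamma} x\cdot e'(\theta)$. The measure $\varrho=\mathfrak h''+\mathfrak h\ge0$ is the radius of curvature of the projection of the convex hull of $\Omega$ to the plane of $e_1,e_2$.

Let $P(\theta,t)>0$ be the Poisson kernel of the cylinder $(\mathbb R/2\pi\mathbb Z)\times(0,a)$ with pole at $(0,a)$. Define
$$\mathcal K(\theta)=a\int_0^aP(\theta,t)\sinh t\,dt,\qquad\mathcal I(e_1,e_2)=\int\mathcal K\,d\varrho .$$
The kernel $\mathcal K$ is even and positive, and
$$\int\mathcal K\,d\theta=\int_0^at\sinh t\,dt=S_0,\qquad\int\mathcal Ke^{il\theta}d\theta=a\int_0^a\frac{\sinh lt}{\sinh la}\sinh t\,dt>0\quad(l\ne0).\tag{4.1}$$

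**Proposition 4.2.** *Suppose that the wavefront set of an $S$-quasimode contains $(x_0,\beta e_1)$, where $x_0$ is strictly exposed and $\nu(x_0)=e_2$. Then $S\le\mathcal I(e_1,e_2)$.*

*Proof.* Regard $v$ and $H$ as functions of $(\theta,t)$. By Lemma 4.1, $v$ is subharmonic and $v(0,a)=H(0,a)$.

Let $V$ be harmonic on the cylinder, equal to $-S$ at $t=0$ and to $H$ at $t=a$. Then $v\le V$ for $0\le t\le a$, and $v\le H$ for $t\ge a$. Since $x_0$ is strictly exposed, both majorants are smooth up to $(0,a)$. The submean inequality on small circles about this point gives
$$\partial_t(H-V)(0,a)\ge0 .$$
On the other hand, $\Delta(H-V)=\sinh t\,\varrho$, and $H-V$ has boundary values $S$ and $0$. By Green's formula,
$$\partial_t(H-V)(0,a)=\big(\mathcal I(e_1,e_2)-S\big)/a .\qquad∎$$

### 4.3. Proof of Theorem 1.3

Let $S_\Omega$ be the essential infimum of $\mathcal I$ over orthonormal pairs. For almost every pair, $e_2$ is the normal at a strictly exposed point. Propositions 3.5 and 4.2 therefore give the lower bound on $W$. In particular, $\mathcal P$ is infinite.

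If $d=2$, the wavefront set of a quasimode contains a circle of $\Sigma$, and $\mathcal I(-e_1,e_2)=\mathcal I(e_1,e_2)$. Hence Lemma 3.4 and Proposition 4.2 give $\limsup S(\lambda)\le S_\Omega$.

If $\Gamma$ is strictly convex, every point is strictly exposed and $\varrho\le1/\kappa_{\min}$. Applying Proposition 4.2 at any point of the wavefront set gives $\limsup S(\lambda)\le S_0/\kappa_{\min}$.

Rotating $(e_1,e_2)$ in its plane translates $\varrho$. By (4.1), the average of $\mathcal I$ over these rotations is $\frac{S_0}{2\pi}\int\mathfrak h\,d\theta$. The average over all pairs is therefore $S_0r_\Omega$, and $S_\Omega\le S_0r_\Omega$.

Suppose that equality holds. Then $\mathcal K*\varrho=S_0r_\Omega$ almost everywhere, for almost every plane. No Fourier coefficient of $\mathcal K$ vanishes, so $\varrho=r_\Omega$. Thus the function $e\mapsto\max_{x\in\Gamma} x\cdot e-r_\Omega|e|$ is linear on almost every plane. By continuity it is linear on every plane, and hence on $\mathbb R^d$. The convex hull of $\Omega$ is then a ball. Its extreme points lie on the connected hypersurface $\Gamma$, so $\Omega$ is that ball.

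Finally, let $\Omega$ be a ball of radius $r$. Since $T$ commutes with rotations, we may choose $f\in\ker T(\lambda)$ in an irreducible representation. Its Cartesian components are then sums of spherical harmonics whose degrees lie in a set $\{l-1,l,l+1\}$. By (3.3), $l/(kr)\to\beta$. The Funk–Hecke formula and Debye's asymptotics for Bessel functions give
$$\|F\|_{L^2(\mathbb S^{d-1})}\le e^{-l(a-\tanh a)+o(k)}=e^{-(S_0r+o(1))k}.$$
By Lemma 3.4, $\liminf S(\lambda)\ge S_0r$. The opposite bound was proved above. ∎

## 5. Exponential localization in frequency

From now on, $\Gamma$ is analytic and strictly convex.

### 5.1. Grauert tubes

For small $\tau_0$, the map $(\rho,t)\mapsto\gamma_\rho(it)$, $0<t\le\tau_0$, parametrizes a neighbourhood of $\Gamma$ in its complexification $\Gamma_{\mathbb C}\subset\mathbb C^d$, with $\Gamma$ removed. Let
$$\Gamma_\tau=\{\gamma_\rho(it):\rho\in\Sigma,\ 0\le t\le\tau\}.$$
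Boutet de Monvel's theorem [BdM, Le] states the following for small $\tau>0$. The operator $e^{-\tau N}$ maps $H^s(\Gamma)$ isomorphically onto the holomorphic functions inside $\Gamma_\tau$ with boundary values in $H^{s+(d-2)/4}(\partial\Gamma_\tau)$. Consequently, for $l\ge1$ and $\tau\le\tau_0$,
$$\sup_{\Gamma_\tau}|1_{[0,l]}(N)g|\le Cl^Ce^{\tau l}\|g\|,\tag{5.1}$$
$$\|1_{[l,\infty)}(N)g\|\le C_\tau l^Ce^{-\tau l}\sup_{\Gamma_\tau}|g|\qquad(g\text{ holomorphic}).\tag{5.2}$$
The first bound is uniform in $\tau\in[0,\tau_0]$, by the three lines theorem along each $\gamma_\rho$.

Put $\Pi_k=1_{[0,k]}(N)$, and $\Pi_m=1_{(m-1,m]}(N)$ for $m=k+1,k+2,\dots$. All frequencies up to glancing thus form a single block. A family $A=A(k)$ is *almost diagonal* if
$$\|\Pi_mA\Pi_l\|\le C(m+l)^{C_1}e^{-c_1|m-l|},$$
where $C_1$ and $c_1>0$ depend only on $\Gamma$. The constant $C$ may depend on other parameters, but not on $k$.

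Bounded functions of $N$ are almost diagonal. So are analytic differential operators, by (5.1), (5.2), Cauchy's estimates and transposition. The class is stable under sums and products.

### 5.2. Layer potentials

Let $G_+(|x-y|)$ be the outgoing fundamental solution of $-\Delta-k^2$, and let $G_-(|x-y|)$ be the decaying fundamental solution of $-\Delta+nk^2$. Let $\mathsf S_\pm$ and $\mathsf D_\pm$ be the operators on $\Gamma$ with kernels $G_\pm$ and $\partial_{\nu(y)}G_\pm$.

**Lemma 5.1.** *The operators $\mathsf S_\pm$, $\mathsf D_\pm$ and $\mathsf D_\pm^t$ are almost diagonal.*

*Proof.* Let $A$ be one of these operators, and let $g=1_{[0,l]}(N)g$ with $l\ge k$. By (5.2) and transposition, it suffices to prove that $Ag$ extends holomorphically, with
$$\sup_{\Gamma_\tau}|Ag|\le Cl^Ce^{\tau l}\|g\|.\tag{5.3}$$
Here $\tau>0$ and the power of $l$ must depend only on $\Gamma$.

*Step 1: a contour through the singularity.* Fix a unit speed geodesic $\gamma$, and put $x=\gamma(0)$, $\xi=\gamma'(0)$ and $\kappa=|\gamma''(0)|$. Fix a small $r_0>0$. For $y\in\Gamma$, let $r$ be its geodesic distance to $x$, and let $\theta=(1-r/r_0)_+$. For $r<r_0$, let $V(y)$ be the parallel transport of $\xi$ from $x$ to $y$. Define
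$$y_t=\exp_y(t\theta V(y)),$$
with $y_t=y$ for $r\ge r_0$.

For small real $t$, the map $y\mapsto y_t$ is a bi-Lipschitz homeomorphism of $\Gamma$ sending $x$ to $\gamma(t)$. Therefore
$$Ag(\gamma(t))=\int_\Gamma A(\gamma(t),y_t)\,g(y_t)\,J_t(y)\,dS(y).\tag{5.4}$$
The Jacobian $J_t(y)$ is holomorphic in $t$ and bounded for small $|t|$. Put $R=((\gamma(t)-y_t)\cdot(\gamma(t)-y_t))^{1/2}$. We claim that there are $r_0$ and $\tau_2$, depending only on $\Gamma$, such that
$$|R|\asymp r,\quad|\arg R|\le\tfrac\pi4\quad(|t|\le\tau_2),\qquad\quad|\operatorname{Im}R|\le(1-\theta)\tau\quad(t=i\tau,\ 0\le\tau\le\tau_2).\tag{5.5}$$

*Step 2: proof of (5.5) for $r<r_0$.* Write $y=\exp_x(z_1\xi+z')$ with $z'\perp\xi$, and set
$$z_1=r\cos\varphi,\qquad t=r_0\zeta\quad(|\zeta|\le\tfrac1{10}),\qquad\sigma=z_1-r\zeta .$$
Consider $R^2$ as an analytic function of the independent variables $t$, $t\theta$, $z_1$, $z'$, and expand it in $z'$.

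- At $z'=0$ we have $y_t=\gamma(t+\sigma)$. So the constant term is $\sigma^2-\kappa^2\sigma^4/12+O(r_0r^4)$.
- The linear term is $2(\gamma(t+\sigma)-\gamma(t))\cdot\mathcal J(t+\sigma)$, where $\mathcal J$ is a Jacobi field of size $O(|z'|)$. By the Gauss lemma, $\mathcal J\cdot\gamma'=0$. Also $\mathcal J\cdot\gamma''=0$, since $\gamma''$ is normal to $\Gamma$. So this term is $O(r^3|z'|)$.
- The remainder is $|z'|^2(1+O(r_0))$.

Let $R_0=(\sigma^2+|z'|^2)^{1/2}=r(1-2\zeta\cos\varphi+\zeta^2)^{1/2}$. Since $r^3|z'|\le r_0(|z'|^2+r^4)$, we obtain
$$R=R_0-\frac{\kappa^2}{24}R_0^3+E,\qquad|E|\le Cr_0r(\sin^2\varphi+r^2),$$
with $C$ independent of $r_0$. This gives the first part of (5.5).

Now take $\zeta=i\epsilon$ with $0<\epsilon\le1/20$. The error $E$ is holomorphic in $\zeta$ and real for real $\zeta$. Cauchy's estimate therefore gives
$$|\operatorname{Im}E|\le C\epsilon r_0r(\sin^2\varphi+r^2).$$
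Write $R_0=r(\alpha_1-i\alpha_2)$. Then $\alpha_1\alpha_2=\epsilon\cos\varphi$ and $\alpha_1^2-\alpha_2^2=1-\epsilon^2$. It follows that
$$(\epsilon^2-\alpha_2^2)(1+\alpha_2^2)=\epsilon^2\sin^2\varphi,$$
so $|\alpha_2|\le\epsilon(1-\frac13\sin^2\varphi)$. Since $\kappa\ge\kappa_{\min}>0$,
$$\Big|\operatorname{Im}\Big(R_0-\frac{\kappa^2}{24}R_0^3\Big)\Big|=r|\alpha_2|\Big(1-\frac{\kappa^2r^2}{24}(3\alpha_1^2-\alpha_2^2)\Big)\le r\epsilon\big(1-c(\sin^2\varphi+r^2)\big).$$
For small $r_0$ this gain absorbs $\operatorname{Im}E$. Hence $|\operatorname{Im}R|\le r\epsilon=(1-\theta)\tau$.

*Step 3: proof of (5.5) for $r\ge r_0$.* By strict convexity, the chord from $x$ to $y$ is uniformly transversal to $\Gamma$. So $|\partial_tR|\le1-c(r_0)$ at $t=0$. This gives (5.5) once $\tau_2$ is small.

*Step 4: conclusion.* In the sector $|\arg R|\le\pi/4$, for bounded $R$, the Hankel function bounds give
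$$|G_\pm(R)|+|RG_\pm'(R)|\le Ck^d|R|^{3/2-d}e^{k|\operatorname{Im}R|}.$$
The normal components of $\gamma(t)-y_t$ at both endpoints are $O(r^2)$. So the kernel in (5.4) is bounded by $Ck^dr^{3/2-d}e^{k|\operatorname{Im}R|}$, which is integrable on $\Gamma$. Hence the right side of (5.4) is holomorphic for $|t|<\tau_2$.

At $t=i\tau$ we have $y_t\in\Gamma_{\theta\tau}$. By (5.1) and (5.5), the exponential factors in (5.4) total at most
$$e^{k(1-\theta)\tau+l\theta\tau}\le e^{l\tau}.$$

All of this is uniform in $\gamma$. The smooth function $Ag$ thus has uniformly convergent Taylor series along all geodesics. By polarization of its homogeneous Taylor polynomials, it extends holomorphically to $\Gamma_\tau$ for some $\tau\le\tau_2$ depending only on $\Gamma$. This extension agrees with (5.4) along each geodesic, and (5.3) follows. ∎

### 5.3. Decay of the Cauchy data

Let $k$ be real. Put $g_\pm=h\Lambda_\pm(k)f$ and $\mathbf f=(f,g_+,g_-)$.

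**Proposition 5.2.** *There is $\tau_1>0$, depending only on $\Gamma$, with the following property. Let $n>1$ and $\epsilon>0$. If $k$ is large, $\|f\|=1$ and $\mathfrak e:=\|T(k)f\|\le1$, then*
$$\|\Pi_m\mathbf f\|\le Ce^{\epsilon k-\tau_1(\beta k-m)}+Ck^C\mathfrak e,\qquad k\le m\le\beta k .$$

*Proof.* Put $f_m=\|\Pi_m\mathbf f\|$. These numbers are bounded, by (3.3) and (D1). Fix a small $\delta>0$. Choose block indices $m_1<m_2<m_3$ within distance $1$ of $(1+\delta)k$, $(1+2\delta)k$ and $(\beta-\delta)k$ respectively.

*Step 1: the elliptic range.* Green's formula gives $\mathsf S_\pm\Lambda_\pm=\frac12\mp\mathsf D_\pm$. In $\{|\xi|>1\}$ the layer potentials are pseudodifferential; see [HZ, §4] and [Ga, Chapter 4]. Precisely, for $\theta\in C_c^\infty((1,\infty))$,
$$\theta(hN)\big(2kq_\pm(hN)\mathsf S_\pm-1\big)=O(h),\qquad\theta(hN)\mathsf D_\pm=O(h)\qquad\text{on }L^2.$$
Write $\mathsf R$ for any almost diagonal operator of norm $O(h)$. By Lemma 5.1,
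$$\theta(hN)\big(g_\pm-q_\pm(hN)f\big)=\mathsf R\mathbf f,\qquad\theta(hN)\big(p(hN)-hB\big)f=\theta(hN)hTf+\mathsf R\mathbf f .$$

Off $\Sigma$, the matrix $(p-b)^{-1}$ is a quadratic polynomial in $b$ whose coefficients are functions of $|\xi|$. It can therefore be quantized by an almost diagonal operator. Applying this operator gives
$$\Pi_m\mathbf f=\Pi_m\mathsf R\mathbf f+O(\mathfrak e),\qquad m_1<m<m_3 .$$
For these $m$,
$$\|\Pi_m\mathsf R\Pi_l\|\le C\min\big(h,\;k^{C_1}e^{-c_1|m-l|/2}\big)\le Ch^{1/2}e^{-2\tau_1|m-l|},$$
provided that $\tau_1\le c_1/(8C_1+8)$. This choice is independent of $n$ and $\delta$. Hence
$$f_m\le Ch^{1/2}\sum_le^{-2\tau_1|m-l|}f_l+C\mathfrak e,\qquad m_1<m<m_3.\tag{5.6}$$

Let $f_*=\max_{m\le m_1}f_m$. For a large constant $C_2$, put
$$w_m=C_2e^{-\tau_1(m_3-m)}+f_*e^{-\tau_1(m-m_1)}+C_2\mathfrak e .$$
Then $f_m\le w_m$ outside $(m_1,m_3)$, and $w_l\le e^{\tau_1|m-l|}w_m$. If $\Theta=\sup_m f_m/w_m$ exceeded $1$, then (5.6) would give $\Theta\le Ch^{1/2}\Theta+\frac12$, which is impossible. So $f_m\le w_m$ for all $m$.

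*Step 2: glancing and below.* Let $\mathcal C_\pm$ be the Calderón projector onto the graph of $h\Lambda_\pm$. Its entries are built from the operators of Lemma 5.1 and the hypersingular operator. By Maue's formula, the hypersingular operator is a sum of terms $D\mathsf S_\pm D$ and constant multiples of $k^2\nu_i\mathsf S_\pm\nu_i$, where $D=\nu_i\partial_j-\nu_j\partial_i$ (see [Mc, Chapters 7–9]). So $\mathcal C_\pm$ is almost diagonal.

Let $\Pi=1_{[0,m_2]}(N)$. We have
$$\Pi(f,g_\pm)=\mathcal C_\pm\Pi(f,g_\pm)+[\Pi,\mathcal C_\pm](f,g_\pm).$$
The first term on the right lies in the graph of $h\Lambda_\pm$. The commutator only couples blocks on opposite sides of $m_2$. Using (D1), and taking $\tau_1$ small in terms of $\Gamma$, we find
$$\|h\Lambda_\pm\Pi f-\Pi g_\pm\|+\|[hB,\Pi]f\|\le Ck^C\sum_le^{-2\tau_1|l-m_2|}f_l\le Ck^Cw_{m_2}.$$
Thus $\|hT\Pi f\|\le Ck^Cw_{m_2}$. By (3.2), the same bound holds for $\Pi f$, and then for $\Pi g_\pm$. Therefore
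$$f_*\le Ck^C\big(e^{-\tau_1(m_3-m_2)}+e^{-\tau_1\delta k}f_*+\mathfrak e\big).$$
The middle term can be absorbed on the left. This bounds $f_m$ for $m\le m_1$, and the inequality $f_m\le w_m$ handles $m>m_1$. Taking $3\tau_1\delta<\epsilon$ completes the proof. ∎

For $\omega\in\mathcal Q$, let
$$M_\tau(\omega)=\max_{\rho\in\Sigma}\operatorname{Im}\big(\omega\cdot\gamma_\rho(i\tau)\big).$$
This is even in $\tau$, and convex by the three lines theorem. So it is also the maximum of $\operatorname{Im}(\omega\cdot z)$ over $\Gamma_\tau$.

Since $\operatorname{Re}\omega\perp\operatorname{Im}\omega$, there is a point maximizing $x\cdot\operatorname{Im}\omega$ at which $\operatorname{Re}\omega$ is tangent to $\Gamma$. Consider the geodesic leaving this point in the direction $\operatorname{Re}\omega$. It shows that the right derivative of $M_\tau(\omega)$ at $\tau=0$ is at least $|\operatorname{Re}\omega|\ge1$. Hence
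$$M_\tau(\omega)\ge H(\omega)+\tau.\tag{5.7}$$

**Corollary 5.3.** *In the setting of Proposition 5.2, fix $0<\tau\le\tau_1$. Then, locally uniformly on $\mathcal Q$,*
$$|F(\omega)|\le Ce^{k(M_\tau(\omega)-\beta\tau+\epsilon)}+Ce^{kH(\omega)}\big(e^{-k((\beta-1)\tau_1-\epsilon)}+k^C\mathfrak e\big).$$

*Proof.* Decompose the integral defining $F$ into blocks. The $m$-th blocks of $e^{-ik\omega\cdot x}$ and $(\omega\cdot\nu)e^{-ik\omega\cdot x}$ are $O(e^{kH(\omega)})$. For $m>k$ they are also $O(m^Ce^{kM_\tau(\omega)-\tau m})$, by (5.2).

Estimate $\Pi_m\mathbf f$ by Proposition 5.2, with a smaller $\epsilon$, for $m\le\beta k$, and by a constant for $m>\beta k$. Use the first of the two bounds above for the block $m=k$ and for the terms containing $\mathfrak e$. Use the second for all other terms, and sum. ∎

## 6. Proof of Theorem 1.1

### 6.1. The upper bound on the widths

Since $\gamma'''\cdot\gamma'=-|\gamma''|^2$, Taylor's formula gives
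$$M(\tau)=\tau+\kappa_{\max}^2\tau^3/6+O(\tau^5).$$
Decrease $\tau_1$ so that $M(\tau)\ge\tau+c\tau^3$ on $[0,\tau_1]$. Then $0<S_*\le(\beta-1)\tau_1$ for every $n>1$. As $n\to\infty$, we have $2(\beta-1)=n^{-1}+O(n^{-2})$. This gives (1.2), and shows that any maximizer $\tau_*$ satisfies
$$\tau_*\sim\frac{\sqrt{2(\beta-1)}}{\kappa_{\max}},\qquad(\beta-1)\tau_*\sim\tfrac32S_*.\tag{6.1}$$

For real $\omega$ we have $H(\omega)=0$ and $M_\tau(\omega)\le M(\tau)$. Lemma 3.4 and Corollary 5.3, with $\tau=\tau_*$, give
$$|\operatorname{Im}\lambda|\le Ck^C\big(e^{-2k(S_*-\epsilon)}+|\operatorname{Im}\lambda|^2\big),\qquad\lambda\in\mathcal P .$$
Since $\operatorname{Im}\lambda=O(h^\infty)$, the last term can be absorbed. Hence $\liminf S(\lambda)\ge S_*$.

### 6.2. The extremal complex geodesic

Let $\rho$ be extremal, and write $\gamma=\gamma_\rho$. For complex $s=\sigma+it$, define the holomorphic functions
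$$\omega(s)=\beta\gamma'(s)+i\sinh a\;\nu(\gamma(s))\in\mathcal Q,\qquad\phi(s)=\omega(s)\cdot\gamma(s)-\beta s .$$
Note that $\omega(0)=\omega_\rho$.

**Lemma 6.1.** *For $n$ sufficiently large, the following hold.*

1. *The vector $\omega(i\tau_*)$ is real, and $\operatorname{Im}\phi(i\tau_*)=-S_*$.*
2. *There is a connected open set $U\subset\{0<t<\tau_*\}$ on which*
$$M_t(\omega(s))-\beta t=\operatorname{Im}\phi(s).$$
*It contains the open segment from $0$ to $i\tau_*$, and an open upper half-disc centred at $0$.*

*Proof.* We use the following fact twice. If $\mathcal J$ is the Jacobi field of a family of real unit speed geodesics, then $\gamma'\cdot\mathcal J$ is a real constant, also at complex times.

(1) The function $M$ is subanalytic, so it is differentiable on $(0,\tau_1)$ outside a finite set [BM]. For large $n$, (6.1) therefore gives $M'(\tau_*)=\beta$.

Let $\omega_*=\operatorname{Im}\gamma(i\tau_*)/M(\tau_*)$, a real unit vector. The function
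$$(\rho',\tau)\mapsto\operatorname{Im}\big(\omega_*\cdot\gamma_{\rho'}(i\tau)\big)-M(\tau)$$
has a maximum at $(\rho,\tau_*)$. The variations of $\gamma_{\rho'}(i\tau)$ at this point are $\delta z=\mathcal J+i\gamma'\delta\tau$. They fill the tangent space of $\Gamma_{\mathbb C}$, and $\delta\tau=\operatorname{Im}(\gamma'\cdot\delta z)$. Hence
$$\operatorname{Im}\big((\omega_*-\beta\gamma'(i\tau_*))\cdot\delta z\big)=0$$
on that complex vector space. So $\omega_*-\beta\gamma'(i\tau_*)$ is normal to $\Gamma_{\mathbb C}$. Since $\omega_*\cdot\omega_*=1$,
$$\omega_*=\beta\gamma'(i\tau_*)\pm i\sinh a\;\nu(\gamma(i\tau_*)).$$
Take the imaginary part of the product with $\nu(\gamma(0))$. Writing $\kappa(\sigma)=|\gamma''(\sigma)|$, we find that the sign is $+$ and that
$$\sinh a=(1+o(1))\,\kappa(0)\tau_*\qquad(n\to\infty).\tag{6.2}$$
Thus $\omega(i\tau_*)=\omega_*$, and $\operatorname{Im}\phi(i\tau_*)=M(\tau_*)-\beta\tau_*=-S_*$.

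(2) We must show that
$$\Delta_s(\rho')=\operatorname{Im}\big(\omega(s)\cdot(\gamma(s)-\gamma_{\rho'}(it))\big)$$
is non-negative on $\Sigma$ for $s\in U$. Let $\rho_\sigma=(\gamma(\sigma),\beta\gamma'(\sigma))$. Since $\omega\cdot\mathcal J=\beta\gamma'\cdot\mathcal J$ is real, $\Delta_s$ vanishes to second order at $\rho_\sigma$ for every $t$.

For $\rho'=(x',\beta\xi')$, put
$$Y=\nu(\gamma(\sigma))\cdot(\gamma(\sigma)-x'),\qquad Z=1-\gamma'(\sigma)\cdot\xi' .$$
Both are non-negative. By strict convexity, $Y+Z\asymp\operatorname{dist}(\rho',\rho_\sigma)^2$. Consequently $|\partial_t^2\Delta_s|\le C(Y+Z)$, with $C$ independent of $n\ge2$. Computing the first two Taylor terms in $t$ gives
$$\Delta_s=\big(\sinh a-\beta\kappa(\sigma)t\big)Y+\beta tZ+O\big(t^2(Y+Z)\big).\tag{6.3}$$
This is non-negative on a small upper half-disc at $0$.

Now let $\sigma=0$. We have $\Delta_0\ge0$. Also $\Delta_{i\tau_*}\ge0$, by (1) and extremality. By (6.2) and (6.3),
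$$\Delta_0+\Delta_{i\tau_*}\ge c\tau_*(Y+Z),$$
with $c$ independent of large $n$. For $t=\vartheta\tau_*$ with $0<\vartheta<1$, linear interpolation in $t$ gives
$$\begin{aligned}\Delta_{it}&\ge(1-\vartheta)\Delta_0+\vartheta\Delta_{i\tau_*}-C\vartheta(1-\vartheta)\tau_*^2(Y+Z)\\&\ge\vartheta(1-\vartheta)\tau_*(c-C\tau_*)(Y+Z).\end{aligned}$$
So for large $n$, the function $\Delta_{it}$ has a unique and non-degenerate minimum at $\rho$. For $s$ near $it$, the function $\Delta_s$ is $C^2$-close to $\Delta_{it}$ and vanishes to second order at $\rho_\sigma$. It is therefore non-negative too. ∎

### 6.3. The lower bound on the widths

Choose $n_0$ so large that, for $n\ge n_0$, Lemma 6.1 holds and
$$\tau_*<\tau_1,\qquad(\beta-1)\tau_*<2S_*.\tag{6.4}$$
This is possible by (6.1).

**Proposition 6.2.** *Let $n\ge n_0$. If the wavefront set of an $S$-quasimode contains an extremal point, then $S\le S_*$.*

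*Proof.* Suppose that $S>S_*$. Let $v$ be as in Lemma 4.1, and define $\omega$ and $\phi$ from the extremal point. The function
$$w(s)=v(\omega(s))-\operatorname{Im}\phi(s)$$
is subharmonic near the segment $[0,i\tau_*]$.

By Corollary 5.3, for $0<t\le\tau_1$,
$$v\le\max\big(M_t-\beta t,\ H-(\beta-1)\tau_1,\ H-2S\big).$$
For $t\le\tau_*$ the first entry is the largest, by (5.7) and (6.4). Lemma 6.1(2) then gives $w\le0$ on $U$.

Near $s=0$, the function $H(\omega(s))$ is smooth. On the real axis it agrees with $\operatorname{Im}\phi(s)$, and both have $t$-derivative $\operatorname{Re}\omega'(\sigma)\cdot\gamma(\sigma)$. For $H$, this holds because the gradient of the support function is the point of support. For $\phi$, it holds because $\omega\cdot\gamma'=\beta$. Lemma 4.1 therefore gives
$$w(0)=0,\qquad w(s)\le Ct^2\quad\text{for }s\text{ near }0 .$$

Suppose that $w$ does not vanish identically on $U$. Then $w<0$ on $U$, by the maximum principle. Comparison with the harmonic measure of an arc gives $w\le-ct$ on a smaller upper half-disc at $0$. The mean of $w$ on a small circle $|s|=r$ is then at most $-cr/\pi+Cr^2<0$. This contradicts $w(0)=0$.

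Hence $w=0$ on $U$. By upper semicontinuity and Lemma 6.1(1),
$$v(\omega(i\tau_*))\ge\operatorname{Im}\phi(i\tau_*)=-S_*>-S .$$
But $\omega(i\tau_*)$ is real, so this contradicts Lemma 4.1. ∎

We can now finish the proof of Theorem 1.1. The upper bounds on the widths were proved in Section 6.1. Part (1) follows from Proposition 6.2 and Proposition 3.5, applied at an extremal point. Part (2) follows from Proposition 6.2 and Lemma 3.4.

For part (3), note that reversing a geodesic conjugates $\gamma(i\tau)$. So both circles of $\Sigma$ contain an extremal point. Every quasimode then has an extremal point in its wavefront set, and Lemma 3.4 and Proposition 6.2 give $\limsup S(\lambda)\le S_*$. ∎
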